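\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem*{CorC}{Corollary C.1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Kr}{K_{\mathrm{reg}}}
\newcommand{\URR}{\mathcal{URR}}
\newcommand{\pX}{\partial X}

\title[Rigidity among all Riemannian metrics]{Marked length spectrum rigidity among all Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

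\begin{abstract}
Let $M$ be a closed manifold of nonpositive curvature whose universal cover contains no flat plane. We prove that every closed Riemannian manifold $N$ with the same dimension and the same marked length spectrum as $M$ has no conjugate points. We deduce that nonpositively curved surfaces of negative Euler characteristic, and negatively curved locally symmetric spaces, are determined by their marked length spectra among all closed Riemannian manifolds of their dimension. This removes every hypothesis on the second metric from the theorems of Otal, Croke, Croke--Fathi--Feldman and Hamenst\"adt. The proof builds a correspondence between geodesics over the regular set of $M$, shows that it is symplectic almost everywhere, and spreads this information along the global stable manifolds of uniformly recurrent and regular vectors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

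The marked length spectrum of a closed Riemannian manifold assigns to each free homotopy class the length of its shortest closed curve. Burns and Katok \cite{BK} conjectured that two negatively curved metrics with the same marked length spectrum are isometric. For surfaces this was proved by Otal \cite{Ot90} and Croke \cite{Cr}. The hypotheses were then weakened by Fathi \cite{Fa}, and further by Croke, Fathi and Feldman.

\begin{theorem}[\cite{CFF}]\label{cff}
Consider two Riemannian metrics on a closed surface of negative Euler characteristic, one of nonpositive curvature and the other without conjugate points. If they have the same marked length spectrum, then they are related by an isometry homotopic to the identity.
\end{theorem}

More recently, Guillarmou, Lefeuvre and Paternain \cite{GLP} treated pairs of Anosov metrics on surfaces, and Guillarmou and Lefeuvre \cite{GL} proved the conjecture for nearby metrics in every dimension. Hamenst\"adt \cite{Ha} proved it when one of the two negatively curved metrics is locally symmetric. She showed that the volumes agree and then applied the following theorem of Besson, Courtois and Gallot, in which $h_{\rm vol}$ denotes volume entropy.

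\begin{theorem}[\cite{BCG}; see also \cite{Ru} for the Cayley case]\label{bcg}
Let $f:N\to M$ be a map of degree one between closed oriented Riemannian manifolds of dimension $n\ge3$, with $M$ locally symmetric of negative curvature. Then $h_{\rm vol}(N)^n\Vol(N)\ge h_{\rm vol}(M)^n\Vol(M)$. If equality holds, then $f$ is homotopic to a homothety.
\end{theorem}

Each of these results on the marked length spectrum restricts \emph{both} metrics, and in each of them neither metric has conjugate points. They therefore leave open the inverse problem in its basic form: which manifolds are determined by their marked length spectrum, with no prior knowledge of the unknown metric? See \cite[Problem 3.1]{Ze}, and \cite[\S3.3]{CKa} for related questions about volume. Some restriction on one of the two metrics is necessary, by examples of Croke and Kleiner \cite{CKl}. Bangert \cite{Ban} gave a positive answer for flat two-tori. We know of no earlier answer for a manifold of negative curvature, even a hyperbolic surface.

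The difficulty is that the spectrum of a general metric sees only minimizing geodesics. These may form a thin subset of the unit tangent bundle and avoid whole regions of the manifold. They need not be hyperbolic, and several of them may lie in one homotopy class. In particular there is no conjugacy of geodesic flows to start from.

In this paper we solve the problem for nonpositively curved surfaces of negative Euler characteristic and for negatively curved locally symmetric spaces.

\subsection{Statement of main results}
All manifolds are connected, $C^\infty$ and of dimension $n\ge2$. Two closed Riemannian manifolds $M$ and $N$ have \emph{the same marked length spectrum} if there is an isomorphism $\pi_1(N)\to\pi_1(M)$, called the marking, under which the shortest closed curves in corresponding free homotopy classes have equal lengths. No assumption is made on the curvature or on the geodesic flow of $N$, and $N$ is not assumed to be aspherical.

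\begin{thmm}\label{A}
Let $M$ be a closed manifold of nonpositive curvature whose universal cover contains no flat plane. Let $N$ be a closed Riemannian manifold with the same dimension and the same marked length spectrum as $M$. Then $N$ has no conjugate points.
\end{thmm}

The hypothesis on $M$ says that $\pi_1(M)$ is Gromov hyperbolic. It holds in negative curvature, and it allows flat strips. The dimensions must be assumed equal, as the example $N=M\times S^2$ shows.

Our second result concerns volume. Its first part holds for every rank one manifold. We write $\Reg$ and $\Sing$ for the regular and singular sets in $SM$, and $\mu$ for the Liouville probability measure.

\begin{thmm}\label{B}
Let $M$ be a closed rank one manifold of nonpositive curvature. Let $N$ be a closed Riemannian manifold with the same dimension and the same marked length spectrum as $M$. Then
\[\Vol(N)\ge\mu(\Reg)\Vol(M).\]
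If $\Sing=\emptyset$, for instance if $M$ has negative curvature, then $\Vol(N)=\Vol(M)$.
\end{thmm}

Hamenst\"adt \cite{Ha} obtained equality of volumes when both manifolds are negatively curved and the Anosov splitting of $M$ is $C^1$. For our purpose the point of Theorem \ref{B} is that $N$ is arbitrary. Whether $\mu(\Reg)=1$ always holds is the ergodicity problem studied in the recent preprints \cite{LL,RRW}, which we do not use.

Combining these theorems with Theorems \ref{cff} and \ref{bcg}, we obtain rigidity.

\begin{thmm}\label{C}
Let $M$ be either
\begin{enumerate}
\item a closed surface of nonpositive curvature and negative Euler characteristic, or
\item a closed locally symmetric space of negative curvature.
\end{enumerate}
Then every closed Riemannian manifold with the same dimension and the same marked length spectrum as $M$ is isometric to $M$, by an isometry inducing the marking.
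\end{thmm}

The following consequence was known for $C^1$ conjugacies \cite{BCG} and for negatively curved $N$ \cite{Ha}.

\begin{CorC}
Let $M$ be a closed locally symmetric space of negative curvature and dimension at least three. If the geodesic flow of a closed Riemannian manifold $N$ is conjugate to that of $M$ by a time-preserving homeomorphism, then $N$ is isometric to $M$.
\end{CorC}

We do not settle the Burns--Katok conjecture for general negatively curved $M$. Nor do we know whether Theorem \ref{A} holds for rank one manifolds containing flats.

One of our tools is taken from Wu's Patterson--Sullivan construction in nonpositive curvature \cite{Wu}. Lacking uniform hyperbolicity, Wu controls his boundary cocycles only over a regular set of full measure. He passes from local to global estimates by means of uniformly recurrent and regular vectors, a notion from \cite{BBE}. The \emph{entire} stable horosphere of such a vector is contracted by the flow, and not merely a Pesin local manifold. We use this contraction in Section 5 to pass from local to global stable manifolds. We do not use the thermodynamic results of \cite{Wu}.

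The proof has three steps. First, cutting and pasting shortest closed geodesics gives an inequality for cycles of corresponding geodesics of $M$ and $N$. Second, over the regular set of $M$ this inequality forces the correspondence to lie in a Lipschitz graph and to be symplectic almost everywhere. So $N$ has a positive volume of minimizing geodesics with nonzero Lyapunov exponents. Third, global contraction in $M$ shows that a single stable manifold of such geodesics sweeps out the whole universal cover of $N$, and a topological argument concludes.

Several ingredients have known sources. Lemma \ref{lengths} is a version of Otal's expression of cross ratios by lengths \cite{Ot92}, and the link between cross ratios and the symplectic form appears in \cite{Ot92,Ha}. The passage from an indefinite quadratic inequality to a Lipschitz graph is Minty's device \cite{Mi}, used in optimal transport by McCann, Pass and Warren \cite{MPW}. The principle that a hyperbolic set of positive volume contains invariant manifolds goes back to Bowen and Ruelle \cite{BR}.

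Section 2 collects background and introduces transition costs. Section 3 constructs the correspondence, and Section 4 shows that it is symplectic. Theorem \ref{A} is proved in Section 5, and the remaining results in Section 6. Two technical lemmas are proved in the Appendix.

\section{Preliminaries}

Throughout, $M=X/\Gamma$ is a closed rank one manifold of nonpositive curvature and $N=Y/\Gamma$ is a closed Riemannian manifold. Here $X$ and $Y$ are the universal covers, both of dimension $n=m+1$. The geodesic flows are $g^t$ on $SX$ and $\phi^t$ on $SY$. A unit vector $u$ has footpoint $\pi u$ and geodesic $c_u$. The Liouville measures $\lambda_M$ and $\lambda_N$ have total masses $\Vol(S^m)\Vol(M)$ and $\Vol(S^m)\Vol(N)$. We use the same notation for a $\Gamma$-invariant object and its quotient.

\subsection{Rank one manifolds}
We refer to \cite{Ba95} and \cite[Section 2]{BCFT}. For $v\in SX$ let $v^\pm\in\pX$ be the endpoints of $c_v$, and let
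\[b_v(x)=\lim_{t\to+\infty}\big(d(x,c_v(t))-t\big),\qquad F_v=b_v+b_{-v}.\]
The Busemann function $b_v$ is convex and $C^2$, and $b_{g^sv}=b_v+s$. It depends continuously on $(v,x)$, and so do its gradient and Hessian. The function $F_v$ is nonnegative and vanishes on $c_v$.

The vector $v$ is \emph{regular} if $c_v$ has no nonzero parallel normal Jacobi field. Equivalently, the Hessian of $F_v$ at $\pi v$ is positive definite on $v^\perp$. In that case $F_v$ vanishes only on $c_v$. The set $\Reg$ of regular vectors is open and nonempty, and $\Sing$ is its complement.

The global stable manifold $W^s(v)$ consists of the vectors based on $\{b_v=0\}$ that point to $v^+$. It is a $C^1$ submanifold homeomorphic to $\RR^m$, and $(u,t)\mapsto c_u(t)$ is a homeomorphism $W^s(v)\times\RR\to X$.

We orient the axes of an isometry in the direction of translation. The next lemma collects results of Ballmann \cite{Ba82}, \cite[\S III.3]{Ba95}.

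\begin{lemma}\label{ballmann}
Let $c$ be a regular geodesic in $X$, and let $o\in X$.
\begin{enumerate}
\item Every pair of boundary points close to $(c(-\infty),c(+\infty))$ is joined by a unique geodesic. This geodesic is regular and depends continuously on the pair.
\item If $\gamma_j\in\Gamma$ and $\gamma_j^{\pm1}o\to c(\pm\infty)$, then for large $j$ the element $\gamma_j$ has an axis, and its endpoints converge to those of $c$.
\item If $c$ is an axis of $\gamma\in\Gamma$, then each endpoint of $c$ is joined to every other point of $\pX$ by a regular geodesic. Moreover $\gamma^j\eta\to c(+\infty)$ for all $\eta\ne c(-\infty)$.
\item The vectors tangent to regular axes are dense in $SX$.
\end{enumerate}
\end{lemma}

A closed nonpositively curved manifold whose universal cover $X$ has no flat plane has rank one \cite{BBE}, and $X$ is Gromov hyperbolic \cite[III.H.1]{BH}. In this case we use three standard facts. Quasi-geodesics stay uniformly close to geodesics with the same endpoints (the Morse lemma). Distinct boundary points are joined by geodesics, and these meet a fixed compact set when the endpoints range over a compact set of distinct pairs. Finally, $\Gamma$ acts minimally on $\pX$.

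\subsection{Uniformly recurrent and regular vectors}
A vector in $SM$ is \emph{uniformly recurrent} if its forward and backward orbits visit each of its neighborhoods with positive lower frequency. Let $\URR$ be the set of uniformly recurrent and regular vectors. It is flow invariant and contains all regular periodic vectors.

\begin{proposition}[{\cite[Lemma 3.4, Proposition 3.10]{BBE}, \cite[\S2.5]{Wu}}]\label{urr}
We have $\lambda_M(\Reg\setminus\URR)=0$. If $v\in\URR\subset SX$, then as $t\to+\infty$:
\begin{enumerate}
\item the norm of $Dg^t$ on $T_vW^s(v)$ decays exponentially;
\item $d(g^tv,g^tu)\to0$, uniformly for $u$ in any compact subset of $W^s(v)$.
\end{enumerate}
\end{proposition}

\subsection{Local stable manifolds}
On $N$ we have only the theory that applies to every smooth volume preserving flow. For almost every $w\in SN$, let $E^s(w)$ be the sum of the Oseledets spaces with negative exponent. It is an isotropic subspace of the contact hyperplane, so $\dim E^s(w)\le m$. We use Pesin's stable manifold and absolute continuity theorems in the following form \cite[Chapters 7 and 8]{BP}, \cite{PS}.

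\begin{theorem}\label{pesin}
For almost every $w$ with $\dim E^s(w)=m$ there is an embedded $C^1$ disc $W^s_{\rm loc}(w)$ through $w$, tangent to $E^s(w)$, whose points $w'$ satisfy $d(\phi^tw,\phi^tw')\to0$ as $t\to+\infty$. These discs depend measurably on $w$. If $\lambda_N(Z)=0$, then $Z\cap W^s_{\rm loc}(w)$ has zero $m$-dimensional volume for almost every such $w$.
\end{theorem}

\subsection{Transition costs}
Fix $r>0$ smaller than half the injectivity radius of $N$. For $v,v'\in SX$ and $w,w'\in SY$ define
\begin{align*}
\kappa_M(v,v')&=\inf_X\,(b_{-v}+b_{v'})\in[-\infty,\infty),\\
\kappa_N(w,w')&=d(c_w(-r),c_{w'}(r))-2r.
\end{align*}
Both quantities measure the length needed to pass from the past of one geodesic to the future of another. If a geodesic joins $v^-$ to $v'^+$, then its points are critical for the convex function $b_{-v}+b_{v'}$, so they realize the infimum.

Write $\ell_M(\gamma)=\min_X d(x,\gamma x)$ and $\ell_N(\gamma)=\min_Yd(y,\gamma y)$. These functions are the two marked length spectra.

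\begin{lemma}\label{lengths}
\begin{enumerate}
\item If $v$ is tangent to a regular axis of $\gamma$, then, locally uniformly in $x,x'\in X$,
\[\lim_{j\to\infty}\big(d(x,\gamma^jx')-j\ell_M(\gamma)\big)=b_v(x)+b_{-v}(x').\]
\item For $i\in\ZZ/k\ZZ$ let $v_i$ be tangent to a regular axis of $\gamma_i$, with $v_i^-\ne v_{i+1}^+$. Then
\[\lim_{j\to\infty}\Big(\ell_M(\gamma_1^j\cdots\gamma_k^j)-j\sum_i\ell_M(\gamma_i)\Big)=\sum_i\kappa_M(v_i,v_{i+1}).\]
\end{enumerate}
\end{lemma}

Let $u_*$ be a unit vector in $SX$ or $SY$. Let $S$ be a small disc in $\exp(u_*^\perp)$ centered at $\pi u_*$, with coordinates $x\in\RR^m$. A \emph{section} at $u_*$ is a small open neighborhood of $u_*$ in the set of unit vectors based on $S$. A vector $u$ in the section has coordinates $z=(x,p)\in\RR^{2m}$, where $p$ is the restriction of $\langle u,\cdot\rangle$ to $TS$.

Poincar\'e maps between sections preserve $\omega=dp\wedge dx$, and the Liouville measure in a flow box is $dz\,dt$. Put
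\[a(z,z')=\tfrac12(p+p')\cdot(x'-x).\]
This is the integral of $p\,dx$ over the segment from $z$ to $z'$.

\begin{lemma}\label{quadratic}
\begin{enumerate}
\item Every regular $v_*\in SX$ has a section on which
\[\kappa_M(z,z')\ge a(z,z')+q_M(z'-z)\]
for some quadratic form $q_M$ of signature $(m,m)$.
\item Every $w_*\in SY$ has a section on which
\[\kappa_N(\zeta,\zeta')\le a(\zeta,\zeta')+q_N(\zeta'-\zeta)\]
for some quadratic form $q_N$ of signature $(m,m)$.
\end{enumerate}
\end{lemma}

Lemmas \ref{lengths} and \ref{quadratic} are proved in the Appendix.

\section{The correspondence of geodesics}

From now on we assume $\ell_M=\ell_N$ and write $\ell$ for this function. As $X$ is contractible, there is a continuous $\Gamma$-equivariant map $f:Y\to X$. It is proper and uniformly continuous, and it is a quasi-isometry.

\subsection{Shortest closed geodesics}

\begin{lemma}\label{rough}
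There is $C>0$ such that $d(fy,fy')\le d(y,y')+C$ for all $y,y'\in Y$.
\end{lemma}

\begin{proof}
Fix $o\in X$ and $y\in Y$. If the lemma fails, cocompactness gives $\gamma_j\in\Gamma$ with $d(o,\gamma_jo)-d(y,\gamma_jy)\to\infty$. We may assume that $\gamma_jo\to\xi$ and $\gamma_j^{-1}o\to\eta$ in $\pX$.

Choose an element of $\Gamma$ with a regular axis whose endpoints avoid $\xi$ and $\eta$. By Lemma \ref{ballmann}(1) and (3), it has a power $\beta$ such that a regular geodesic joins $\beta^{-1}\eta$ to $\xi$. Now $\gamma_j\beta o\to\xi$ and $(\gamma_j\beta)^{-1}o\to\beta^{-1}\eta$. By Lemma \ref{ballmann}(1) and (2), the axes of $\gamma_j\beta$ meet a fixed compact set for large $j$. Hence
\[d(o,\gamma_jo)-O(1)\le\ell(\gamma_j\beta)\le d(y,\gamma_jy)+O(1),\]
a contradiction.
\end{proof}

In nonpositive curvature $\ell(\gamma^j)=j\ell(\gamma)$ for $j\ge1$. So all iterates of a shortest closed geodesic of $N$ in the class of $\gamma\ne1$ are again shortest. It therefore lifts to a globally minimizing geodesic of $Y$ which $\gamma$ translates by $\ell(\gamma)$. We call such a lift a \emph{minimal axis} of $\gamma$.

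\begin{definition}
A pair $(v,w)\in SX\times SY$ is \emph{axial} if, for some $\gamma\in\Gamma$, the vector $v$ is tangent to a regular axis of $\gamma$ and $w$ is tangent to a minimal axis of $\gamma$. Let $K\subset SY$ be the closure of the set of all $w$ that occur in axial pairs.
\end{definition}

The set $K$ is invariant under $\Gamma$, the flow and the flip. Every vector in $K$ is tangent to a globally minimizing geodesic. Theorem \ref{A} will follow once we show that $K=SY$.

\begin{proposition}\label{cyclic}
For any axial pairs $(v_i,w_i)$, $i\in\ZZ/k\ZZ$,
\[\sum_i\kappa_M(v_i,v_{i+1})\le\sum_i\kappa_N(w_i,w_{i+1}).\]
\end{proposition}

\begin{proof}
If $v_i^-=v_{i+1}^+$ for some $i$, the left side is $-\infty$. Otherwise let $\gamma_i$ be the element associated with $(v_i,w_i)$, and let $j$ be large.

Start at $c_{w_1}(r)$ and follow the minimal axis to $\gamma_1^jc_{w_1}(-r)$. Take a shortest segment to $\gamma_1^jc_{w_2}(r)$, follow the geodesic $\gamma_1^jc_{w_2}$ to $\gamma_1^j\gamma_2^jc_{w_2}(-r)$, and continue in this way. After $k$ transitions the path reaches $\gamma_1^j\cdots\gamma_k^jc_{w_1}(r)$. Adding up its length gives
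\[\ell(\gamma_1^j\cdots\gamma_k^j)\le j\sum_i\ell(\gamma_i)+\sum_i\kappa_N(w_i,w_{i+1}).\]
Now apply Lemma \ref{lengths}(2).
\end{proof}

\begin{lemma}\label{ends}
For $w\in K$, the limits $w^\pm=\lim_{t\to\pm\infty}f(c_w(t))$ exist in $\pX$ and are continuous in $w$. For an axial pair $(v,w)$ we have $w^\pm=v^\pm$. If $b$ is a Busemann function centered at $w^+$, then $t\mapsto b(f(c_w(t)))+t$ has oscillation at most $C$ on $\RR$.
\end{lemma}

\begin{proof}
Put $x_t=f(c_w(t))$. Suppose first that $(v,w)$ is axial, and let $\beta(t)=b_v(x_t)+t$. Lemma \ref{rough} gives $\beta(s)\le\beta(t)+C$ for $s<t$. Since $\beta$ is periodic, its oscillation is at most $C$.

For $t>C$ let $\theta_t$ be the angle at $x_0$ between $x_t$ and $v^+$. By convexity of $b_v$,
\[t-C\le b_v(x_0)-b_v(x_t)\le d(x_0,x_t)\cos\theta_t.\]
Thus $d(x_0,x_t)\ge t-C$ and $\cos\theta_t\ge(t-C)/(t+C)$. So the unit vector at $x_0$ pointing to $x_t$ converges as $t\to+\infty$, uniformly on a dense subset of $K$. For each fixed $t>C$ it is continuous in $w\in K$. It therefore converges uniformly on $K$.

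This proves the assertions about $w^+$, and the oscillation bound passes to the closure. For $w^-$, use the flip.
\end{proof}

\subsection{The regular part}
Let $\Kr$ be the set of $w\in K$ for which a regular geodesic of $X$ joins $w^-$ to $w^+$. By Lemma \ref{ballmann}(1), this geodesic is unique and $\Kr$ is open in $K$. Define $\Pi w$ to be the unique vector $v$ tangent to this geodesic with
\[\int_0^{2C}\big(b_v(f(c_w(t)))+t\big)\,dt=0.\]
The map $\Pi:\Kr\to\Reg$ is continuous and $\Gamma$-equivariant. By Lemma \ref{ends},
\begin{equation}\label{height}
|b_{\Pi w}(f(c_w(t)))+t|\le C\qquad(t\in\RR).
\end{equation}

\begin{lemma}\label{onto}
We have $\Pi(\phi^tw)=g^{\tau(w,t)}\Pi w$, where $|\tau(w,t)-t|\le C$ and $\partial_t\tau\ge\frac12$. Moreover $\Pi(\Kr)=\Reg$.
\end{lemma}

\begin{proof}
With $\beta(t)=b_{\Pi w}(f(c_w(t)))+t$, the definition gives
\[\tau(w,t)=t-\frac1{2C}\int_t^{t+2C}\beta(s)\,ds.\]
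The first statement follows from \eqref{height} and the oscillation bound.

Let $(v,w)$ be axial for $\gamma$, and let $x$ lie on the curve $f\circ c_w$. By Lemmas \ref{lengths}(1) and \ref{rough},
\[F_v(x)=\lim_{j\to\infty}\big(d(x,\gamma^jx)-j\ell(\gamma)\big)\le C.\]
The curve runs from $v^-$ to $v^+$, so it meets the hypersurface $\exp(v^\perp)$. Slide $w$ along its orbit so that $f(\pi w)$ lies on this hypersurface.

When $v$ ranges over a compact subset of $\Reg$, there is $\epsilon>0$ with $F_v(\exp u)\ge\epsilon$ for all unit vectors $u\perp v$. By convexity, $F_v(\exp u)\ge\epsilon|u|$ for $u\perp v$ with $|u|\ge1$. Hence $d(f(\pi w),\pi v)\le\max\{1,C/\epsilon\}$.

Given $v\in\Reg$, Lemma \ref{ballmann}(4) thus provides axial pairs $(v_j,w_j)$ with $v_j\to v$ and $(w_j)$ bounded. Any limit point $w$ of $(w_j)$ satisfies $w^\pm=v^\pm$. So $\Pi$ maps the orbit of $w$ onto that of $v$.
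\end{proof}

\section{Symplectic structure of the correspondence}

\subsection{A Lipschitz graph}
Let $w_*\in\Kr$ and let $v_*$ lie on the orbit of $\Pi w_*$. Choose sections $\Sigma_M$ at $v_*$ and $\Sigma_N$ at $w_*$ as in Lemma \ref{quadratic}. After shrinking $\Sigma_N$, the map $\Pi$ induces a continuous map
\[h:K\cap\Sigma_N\to\Sigma_M,\]
where $h(\zeta)$ lies on the orbit of $\Pi\zeta$. At this stage we do not know that its domain has positive measure.

Call $\zeta$ a \emph{symplectic point} if it is a Lebesgue density point of $K\cap\Sigma_N$ and
\[h(\zeta')-h(\zeta)=L(\zeta'-\zeta)+o(|\zeta'-\zeta|)\qquad(\zeta'\in K\cap\Sigma_N)\]
for some linear symplectic map $L$. The density condition makes $L$ unique.

\begin{proposition}\label{symplectic}
Almost every point of $K\cap\Sigma_N$ is symplectic. For every Borel set $A\subset K\cap\Sigma_N$,
\begin{equation}\label{area}
\operatorname{Leb}(A)=\int_{\Sigma_M}\#\big(A\cap h^{-1}(z)\big)\,dz.
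\end{equation}
\end{proposition}

\begin{proof}
Let $G=\{(h(\zeta),\zeta)\}\subset\RR^{4m}$ be the graph of $h$. The quadratic form
\[Q(z,\zeta)=q_N(\zeta)-q_M(z)\]
has signature $(2m,2m)$. Axial pairs are dense in $G$. By Proposition \ref{cyclic}, Lemma \ref{quadratic} and continuity, every cycle of points $u_i=(z_i,\zeta_i)\in G$ satisfies
\begin{equation}\label{cycle}
\sum_i\big(a(z_i,z_{i+1})-a(\zeta_i,\zeta_{i+1})\big)\le\sum_iQ(u_{i+1}-u_i).
\end{equation}

\textbf{Step 1.} Since $a$ is antisymmetric, cycles of length two give $Q(u'-u)\ge0$ for all $u,u'\in G$. Choose linear coordinates $(e,e')\in\RR^{2m}\times\RR^{2m}$ in which $Q=|e|^2-|e'|^2$. Then $G$ is the graph of a $1$-Lipschitz map over a $\sigma$-compact set $E\subset\RR^{2m}$. Extend this map to a Lipschitz map on $\RR^{2m}$, and parametrize its graph by $e$. In the original coordinates we obtain a Lipschitz map
\[U=(U_M,U_N):\RR^{2m}\to\RR^{2m}\times\RR^{2m},\qquad U(E)=G.\]
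The map $U_N$ is injective on $E$, and $U_M=h\circ U_N$ there.

\textbf{Step 2.} Almost every $e\in E$ is a density point of $E$ at which $U$ is differentiable. Fix such a point, and let $T$ be the image of $DU(e)$. Every $u\in T$ is a limit, as $\epsilon\to0$, of vectors $(u^\epsilon-U(e))/\epsilon$ with $u^\epsilon\in G$. Both sides of \eqref{cycle} are translation invariant and homogeneous of degree two. Hence \eqref{cycle} holds for all cycles in $T$.

Take an oriented triangle $\Delta\subset T$, divide each side into $k$ equal parts, and apply \eqref{cycle} to the division points. Write $\omega_M,\omega_N$ for the symplectic forms of the two factors. By Stokes' theorem the left side equals $\int_\Delta(\omega_M-\omega_N)$, whereas the right side is $O(1/k)$. So this integral is nonpositive. Reversing the orientation shows that it is zero. Thus
\begin{equation}\label{lagrangian}
DU_M(e)^*\omega=DU_N(e)^*\omega.
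\end{equation}

\textbf{Step 3.} Taking $m$-th exterior powers in \eqref{lagrangian} gives $\det DU_M=\det DU_N$ almost everywhere on $E$. Apply the area formula to $U_N$ and to $U_M$ on the set $E\cap U_N^{-1}(A)$. This yields \eqref{area}.

The area formula also shows that almost every $\zeta\in K\cap\Sigma_N$ has the form $U_N(e)$, with $e$ as in Step 2 and $DU_N(e)$ invertible. If $\zeta'\to\zeta$ in $K\cap\Sigma_N$, then the corresponding parameters tend to $e$, because $h$ is continuous. So $h$ is differentiable at $\zeta$ with derivative $DU_M(e)DU_N(e)^{-1}$. This map is symplectic by \eqref{lagrangian}. Finally, almost every point of $K\cap\Sigma_N$ is a density point.
\end{proof}

Poincar\'e maps are symplectic diffeomorphisms which preserve $K$ and intertwine the maps $h$. So the notion of a symplectic point is independent of the sections and is flow invariant. At such a point $w\in\Kr$ we obtain an isomorphism $L_w$ from the contact hyperplane at $w$ to that at $\Pi w$. It is measurable in $w$ and satisfies
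\begin{equation}\label{cocycle}
L_{\phi^tw}\circ D\phi^t=Dg^{\tau(w,t)}\circ L_w.
\end{equation}
By \eqref{area}, images and preimages under $\Pi$ of flow invariant null sets are null.

\subsection{The volume of the regular part}

\begin{corollary}\label{mass}
On the compact quotients,
\[\lambda_N(\Kr)=\int_{\Reg}\#\Pi^{-1}(v)\,d\lambda_M(v)\ge\lambda_M(\Reg)>0.\]
\end{corollary}

\begin{proof}
Let $\mathcal G=\{(g^s\Pi w,w):w\in\Kr,\ s\in\RR\}\subset SX\times SY$. For every Borel function $\psi\ge0$ on $\mathcal G$,
\[\int_{\Kr}\int_\RR\psi(g^s\Pi w,w)\,ds\,d\lambda_N(w)
=\int_{\Reg}\sum_{w\in\Pi^{-1}(v)}\int_\RR\psi(v,\phi^tw)\,dt\,d\lambda_M(v).\]
Indeed, if $\psi$ is supported in a product of small flow boxes, then by \eqref{area} both sides equal $\int\psi(g^sh(\zeta),\phi^t\zeta)\,d\zeta\,ds\,dt$. The general case follows by a countable decomposition.

This is an equality of $\Gamma$-invariant measures, so it descends to $\mathcal G/\Gamma$. Apply it there to the indicator function of $\{|b_v(f(\pi w))|\le T\}$. The inner integral on the left is $2T$. By \eqref{height}, each inner integral on the right lies between $2T-2C$ and $2T+2C$. Divide by $2T$ and let $T\to\infty$. The inequality follows from Lemma \ref{onto}.
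\end{proof}

\section{Absence of conjugate points}

\subsection{From local to global stable manifolds}

\begin{lemma}\label{local}
Almost every $w\in\Kr$ is a symplectic point with $\Pi w\in\URR$, $\dim E^s(w)=m$ and $W^s_{\rm loc}(w)\subset K$.
\end{lemma}

\begin{proof}
We work on the compact quotients. The first two properties follow from Propositions \ref{symplectic} and \ref{urr}.

By Poincar\'e recurrence, for almost every $w\in\Kr$ there are times $t_j\to+\infty$ along which $\|L_{\phi^{t_j}w}^{-1}\|$ is bounded. Let $u\in L_w^{-1}(T_{\Pi w}W^s(\Pi w))$. By \eqref{cocycle}, Lemma \ref{onto} and Proposition \ref{urr}(1), the norms $\|D\phi^{t_j}u\|$ decay exponentially in $t_j$. Lyapunov exponents exist as limits almost everywhere, so $u\in E^s(w)$. Hence $\dim E^s(w)=m$.

Almost every vector of $SN$ belongs to its own forward limit set. By Theorem \ref{pesin}, such vectors are dense in $W^s_{\rm loc}(w)$ for almost every $w\in\Kr$. Their forward limit set is that of $w$, which lies in the closed invariant set $K$. So they belong to $K$, and therefore the whole disc does.
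\end{proof}

For $w\in\Kr\subset SY$ put
\[\mathcal W(w)=\{w'\in\Kr:\ d(\phi^tw,\phi^tw')\to0\text{ as }t\to+\infty\}.\]
Every $w'\in\mathcal W(w)$ has $w'^+=w^+$. So the orbit of $\Pi w'$ meets $W^s(\Pi w)$ in exactly one vector, which we call $H_w(w')$. The map $H_w:\mathcal W(w)\to W^s(\Pi w)$ is continuous, and
\begin{equation}\label{equivariance}
H_{\phi^tw}\circ\phi^t=g^{\tau(w,t)}\circ H_w.
\end{equation}

Pesin theory alone does not prevent a global stable manifold in $SY$ from being bounded. The next lemma rules this out by using the contraction of entire horospheres in $X$.

\begin{lemma}\label{discs}
There are $w\in\Kr$ and closed $m$-discs $D_j\subset\mathcal W(w)$ with the following properties, where $v=\Pi w$.
\begin{enumerate}
\item The set $H_w(\partial D_j)$ misses $v$, and $H_w|_{D_j}$ has degree $\pm1$ at $v$.
\item Each compact subset of $W^s(v)$ is disjoint from $H_w(\partial D_j)$ for large $j$.
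\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be as in Lemma \ref{local}. Since $\Kr$ is open in $K$, a neighborhood of $w$ in $W^s_{\rm loc}(w)$ lies in $\mathcal W(w)$. After projecting along the flows to sections, the restriction of $H_w$ to this neighborhood becomes a restriction of $h$. It is thus a continuous map between $m$-dimensional $C^1$ manifolds which is differentiable at $w$ with injective derivative.

Consequently there is a small closed disc $D(w)$ about $w$ on which $H_w$ has degree $\pm1$ at $\Pi w$, and
\[\rho(w):=d\big(\Pi w,H_w(\partial D(w))\big)>0.\]
We choose these discs measurably and $\Gamma$-equivariantly.

By Corollary \ref{mass} and Poincar\'e recurrence, there are such a $w$, a number $\rho>0$ and times $t_j\to+\infty$ with $\rho(\phi^{t_j}w)\ge\rho$. Set $D_j=\phi^{-t_j}D(\phi^{t_j}w)$ and $\tau_j=\tau(w,t_j)$. Then (1) follows from \eqref{equivariance}. The same identity gives
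\[d(g^{\tau_j}v,g^{\tau_j}u)\ge\rho\qquad\text{for all }u\in H_w(\partial D_j).\]
Since $v\in\URR$ and $\tau_j\to+\infty$, Proposition \ref{urr}(2) gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{A}}
In this subsection $X$ contains no flat plane. Write $K_y=K\cap S_yY$.

\begin{proposition}\label{surjective}
For every $y\in Y$, the map $K_y\to\pX$, $w\mapsto w^+$, is surjective.
\end{proposition}

\begin{proof}
Take $w$, $v$ and $D_j$ from Lemma \ref{discs}. On $\mathcal W(w)\times\RR$ define
\[\Psi(w',t)=c_{w'}(t)\in Y,\qquad\Psi_0(w',t)=c_{H_w(w')}(t)\in X.\]
We claim that $d(f\circ\Psi,\Psi_0)\le R$ for a constant $R$.

The function $b_v(f(c_{w'}(t)))+t$ has oscillation at most $C$. As $t\to+\infty$, it differs by $o(1)$ from the same function for $w$. By \eqref{height}, its absolute value is therefore at most $2C$. By the Morse lemma, $f(c_{w'}(t))$ lies within a uniform distance $R_0$ of some point $c_{H_w(w')}(s)$. There $b_v=-s$, so $|s-t|\le2C+R_0$. The claim holds with $R=2C+2R_0$.

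Fix $y\in Y$, and choose a closed metric ball $B\subset Y$ containing $y$ and the compact set $f^{-1}(\pi v)$. Let $\Omega=D_j\times[-T,T]$. Recall that $(u,t)\mapsto c_u(t)$ is a homeomorphism $W^s(v)\times\RR\to X$. By Lemma \ref{discs}, for large $j$ and $T$ the set $\Psi_0(\partial\Omega)$ is at distance greater than $R$ from $f(B)\cup\{\pi v\}$, and $\Psi_0|_\Omega$ has degree $\pm1$ at $\pi v$.

It follows that $\Psi(\partial\Omega)$ misses $B$. Also, the geodesic homotopy from $\Psi_0$ to $f\circ\Psi$ misses $\pi v$ on $\partial\Omega$. Hence the composition
\[H_n(\Omega,\partial\Omega)\xrightarrow{\ \Psi_*\ }H_n(Y,Y\setminus B)\xrightarrow{\ f_*\ }H_n(X,X\setminus\{\pi v\})\]
is nonzero. Since $Y$ is orientable and $B$ is compact and connected, the middle group maps isomorphically onto $H_n(Y,Y\setminus\{y\})$. So $\Psi|_\Omega$ has nonzero degree at $y$, and $y\in\Psi(\Omega)$. This gives a vector of $K_y$ with forward endpoint $w^+$.

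The set of $\xi\in\pX$ which lie in the image of $K_y$ for every $y$ is thus nonempty. It is closed and $\Gamma$-invariant, so it equals $\pX$.
\end{proof}

\begin{proposition}\label{injective}
For every $y\in Y$, the map $K_y\to\pX$, $w\mapsto w^+$, is injective.
\end{proposition}

\begin{proof}
Let $w,w'\in K_y$ have the same forward endpoint $\xi$. Choose axial pairs $(v_j,w_j)$ and $(v_j',w_j')$ with $w_j\to w$ and $w_j'\to w'$. By the Morse lemma we may slide $v_j,v_j'$ along their orbits and pass to a subsequence so that $v_j\to v$ and $v_j'\to v'$. Then $v^+=v'^+=\xi$, while $v^-$ and $v'^-$ differ from $\xi$.

For large $j$, the geodesics from $v_j^-$ to $v_j'^+$, and from $v_j'^-$ to $v_j^+$, meet a fixed compact set. So the infima defining $\kappa_M(v_j,v_j')$ and $\kappa_M(v_j',v_j)$ are attained in that set. We may therefore pass to the limit in Proposition \ref{cyclic} and obtain
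\[\kappa_M(v,v')+\kappa_M(v',v)\le\kappa_N(w,w')+\kappa_N(w',w).\]

As $v^+=v'^+$, we have $b_{v'}=b_v+s$ for a constant $s$. Thus $\kappa_M(v,v')=s$ and $\kappa_M(v',v)=-s$, and the left side is zero. If $w\ne w'$, both terms on the right are negative, because a geodesic with a corner at $y$ is not minimizing. Hence $w=w'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{ends} and Propositions \ref{surjective} and \ref{injective}, the compact set $K_y$ is homeomorphic to the $m$-sphere $\pX$. It lies in the $m$-sphere $S_yY$, so $K_y=S_yY$ by invariance of domain. Thus $K=SY$. Every geodesic of $Y$ is globally minimizing, and so $N$ has no conjugate points.
\end{proof}

In particular $Y$ is contractible, and $f$ descends to a homotopy equivalence $N\to M$.

\section{Volume and rigidity}

\begin{proof}[Proof of Theorem \ref{B}]
The inequality follows from Corollary \ref{mass}.

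Suppose $\Sing=\emptyset$. Then $X$ has no flat plane, so $K=SY$ by Section 5. For each $w\in K$, the endpoints of the quasi-geodesic $f\circ c_w$ are distinct, so $\Kr=SY$. Thus $\Pi$ descends to a continuous map $SN\to SM$. Orient both unit tangent bundles by $dt\wedge\omega^m$.

Move the footpoint of $\Pi w$ along a geodesic segment to $f(\pi w)$, keeping the vector directed at $w^+$. This is an equivariant homotopy from $\Pi$ to a map of sphere bundles covering $f$. By Propositions \ref{surjective} and \ref{injective}, that map is a homeomorphism on every fiber. Since $f$ induces a homotopy equivalence of the bases, $\Pi$ is a homotopy equivalence. So $\deg\Pi=\pm1$.

For almost every $v\in SM$, all points of $\Pi^{-1}(v)$ are symplectic. In flow box coordinates near such a point, $\Pi$ has the form
\[(\zeta,t)\mapsto(h(\zeta),\sigma(\zeta,t)).\]
Here $\sigma$ is strictly increasing in $t$ by Lemma \ref{onto}, and $h$ has a derivative of determinant one at the point. Each preimage is therefore isolated and has local degree $+1$. Hence $\#\Pi^{-1}(v)=\deg\Pi=1$ for almost every $v$. Corollary \ref{mass} now gives $\lambda_N(SN)=\lambda_M(SM)$, that is, $\Vol(N)=\Vol(M)$.
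\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
In both cases $X$ has no flat plane, so Theorem \ref{A} applies. If $n=2$, the marking is induced by a diffeomorphism, and the conclusion follows from Theorem \ref{cff}.

Let $n\ge3$, so that $M$ is locally symmetric. Suppose first that both manifolds are orientable. The homotopy equivalence $f$ has degree one for suitable orientations. Counting orbit points in balls, Lemma \ref{rough} gives $h_{\rm vol}(N)\le h_{\rm vol}(M)$. The volumes agree by Theorem \ref{B}. So equality holds in Theorem \ref{bcg}, and $f$ is homotopic to a homothety. As the volumes agree, this homothety is an isometry.

In general, apply this argument to a finite index subgroup of $\Gamma$ that preserves orientations. We obtain an isometry $I:Y\to X$ at bounded distance from $f$. For $\gamma\in\Gamma$, the isometry $\gamma I\gamma^{-1}I^{-1}$ of $X$ has bounded displacement, so it is the identity. Hence $I$ descends to an isometry $N\to M$ inducing the marking.
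\end{proof}

\begin{proof}[Proof of Corollary C.1]
Since $SN$ and $SM$ are homeomorphic, $\dim N=\dim M\ge3$. So the fundamental groups of the unit tangent bundles are those of $N$ and $M$, and the conjugacy defines a marking. It matches closed geodesics in corresponding classes and preserves their lengths. A shortest closed curve in a nontrivial class is a closed geodesic, so the marked length spectra agree. Now apply Theorem \ref{C}.
\end{proof}

\section{Appendix: Proofs of two technical lemmas}

Both proofs use the following elementary remark. Two unit vectors at a point of a hypersurface are equal if they have the same tangential component and point to the same side.

\begin{proof}[Proof of Lemma \ref{lengths}]
(1) The functions involved are uniformly Lipschitz, so it suffices to prove pointwise convergence. The triangle inequality through $c_v(j\ell_M(\gamma)/2)$ bounds the upper limit by $b_v(x)+b_{-v}(x')$.

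For the lower limit, let $y$ be any point of the segment $[x,\gamma^jx']$. Then
\begin{align*}
d(x,\gamma^jx')&\ge b_v(x)-b_v(y)+b_{-v}(\gamma^jx')-b_{-v}(y)\\
&=j\ell_M(\gamma)+b_v(x)+b_{-v}(x')-F_v(y).
\end{align*}
These segments converge to the ray from $x$ to $v^+$. By Proposition \ref{urr}(2), this ray approaches $c_v$, so $F_v$ tends to zero along it. Thus for large $j$ we can choose $y$ with $F_v(y)$ as small as we wish.

(2) By Lemma \ref{ballmann}(3), a regular geodesic $c_{u_i}$ joins $v_i^-$ to $v_{i+1}^+$. Then
\[b_{-v_i}+b_{v_{i+1}}=F_{u_i}+\kappa_M(v_i,v_{i+1}).\]
Let $S_i\subset\exp(u_i^\perp)$ be a closed disc centered at $\pi u_i$. On $S_1\times\dots\times S_k$ consider
\[\Phi_j(y_1,\dots,y_k)=\sum_i\big(d(y_{i-1},\gamma_i^jy_i)-j\ell_M(\gamma_i)\big),\qquad y_0=y_k.\]
By (1), $\Phi_j$ converges uniformly to $\sum_i\big(F_{u_i}(y_i)+\kappa_M(v_i,v_{i+1})\big)$. The limit attains its minimum only at the centers. Hence the minimizers of $\Phi_j$ converge to the centers, and $\min\Phi_j\to\sum_i\kappa_M(v_i,v_{i+1})$.

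Take $j$ large and let $(y_i)$ be a minimizer. At $y_i$, consider the unit vector arriving from $\gamma_i^{-j}y_{i-1}$ and the unit vector leaving toward $\gamma_{i+1}^jy_{i+1}$. Both are close to $u_i$. By the first variation formula they have the same component tangent to $S_i$, so they are equal.

Therefore the path through
\[y_0,\quad\gamma_1^jy_1,\quad\gamma_1^j\gamma_2^jy_2,\quad\dots,\quad\gamma_1^j\cdots\gamma_k^jy_k\]
extends periodically to a geodesic, which is an axis of $\gamma_1^j\cdots\gamma_k^j$. Hence
\[\ell_M(\gamma_1^j\cdots\gamma_k^j)=j\sum_i\ell_M(\gamma_i)+\min\Phi_j,\]
which proves (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{quadratic}]
Write $A[u]=u^{T}Au$. Let $A,B$ be symmetric matrices such that $\Theta=A+B$ is positive definite. For $z=(x,p)$ and $z'=(x',p')$ set
\[P(y)=p\cdot(y-x)+\tfrac12A[y-x]-p'\cdot(y-x')+\tfrac12B[y-x'].\]
Put $\delta x=x'-x$ and $\delta p=p'-p$. Substituting $y=\frac12(x+x')+u$ and completing the square gives
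\begin{equation}\label{square}
\min_{\RR^m}P=a(z,z')+\tfrac18\Theta[\delta x]-\tfrac12\Theta^{-1}\big[\delta p-\tfrac12(A-B)\delta x\big].
\end{equation}
The last two terms form a quadratic form of signature $(m,m)$ in $z'-z$. The minimizer is within $O(|z'-z|)$ of $x$.

(1) Let $v,v'$ have coordinates $z,z'$. The restriction of $b_{-v}$ to $S$ vanishes at $x$ with differential $p$. The restriction of $b_{v'}$ vanishes at $x'$ with differential $-p'$.

Let $A_0,B_0$ be their coordinate Hessians at the center when $v=v'=v_*$. Since $v_*$ is regular, $A_0+B_0$ is positive definite. Take $A=A_0-\epsilon I$ and $B=B_0-\epsilon I$, with $\epsilon>0$ so small that $A+B$ is still positive definite. By continuity of the Hessians and Taylor's formula,
\[b_{-v}+b_{v'}\ge P\]
on a fixed small closed coordinate ball $S'\subset S$ about the center, for all $v,v'$ near $v_*$.

On $S'$ the function $F_{v_*}$ vanishes only at the center. So, for $v,v'$ close enough to $v_*$, the minimum of $b_{-v}+b_{v'}$ on $S'$ is attained at an interior point near the center. There the unit vectors $\nabla b_{-v}$ and $-\nabla b_{v'}$ are close to $v_*$ and have the same tangential component, so they are equal. This point is critical for the convex function $b_{-v}+b_{v'}$ on $X$, so it realizes $\kappa_M(v,v')$. Thus $\kappa_M(v,v')\ge\min P$, and \eqref{square} proves (1).

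(2) Let $w,w'$ near $w_*$ have coordinates $(x,p)$ and $(x',p')$. Near $\pi w_*$, the functions
\[d(c_w(-r),\cdot)-r\qquad\text{and}\qquad d(\cdot,c_{w'}(r))-r\]
are smooth, with uniformly bounded second derivatives. Their restrictions to $S$ vanish at $x$ and $x'$, with differentials $p$ and $-p'$. So their sum is at most $P$ near the center, if $A=B$ is a large multiple of $I$. By the triangle inequality, their sum is everywhere at least $\kappa_N(w,w')$. Evaluate at the minimizer of $P$ and use \eqref{square}.
\end{proof}

\end{document}
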